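# Moderate measures, continuous subsolutions, and uniqueness for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Dinh–Nguyên–Sibony conjecture: a measure on a compact Kähler or Hermitian manifold has a Hölder continuous Monge–Ampère potential if and only if it is moderate. We answer Kołodziej's continuous subsolution problem negatively in every dimension $n\ge2$, and likewise his question on bounded subsolutions on compact Kähler manifolds. Finally, we show that solutions of the degenerate Hermitian Monge–Ampère equation are unique on surfaces for measures dominated by capacity, while uniqueness fails in every dimension $n\geq 3$, even for smooth solutions.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$. Write $dd^c=\frac i\pi\partial\bar\partial$, $\omega_u=\omega+dd^cu$, and
$$\operatorname{cap}_\omega(E)=\sup\Big\{\int_E\omega_w^n:\ w\in PSH(X,\omega),\ 0\le w\le1\Big\}.$$
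Given a finite positive measure $\mu\neq0$, we consider the equation
$$\omega_u^n=c\,\mu,\qquad u\in PSH(X,\omega),\quad c>0. \tag{1.1}$$
We call $\mu$ *dominated by capacity* if $\mu(E)\le \operatorname{cap}_\omega(E)/h(\operatorname{cap}_\omega(E)^{-1/n})$ for all Borel sets $E$, where $h>0$ is increasing and $\int_1^\infty x^{-1}h(x)^{-1/n}dx<\infty$. Our starting point is the following result.

**Theorem 1.1** (Kołodziej–Nguyen [KN21, Theorems 1.1 and 1.2]).

1. *If $\mu$ is dominated by capacity, then (1.1) has a continuous solution.*
2. *Suppose that $\mu\le C\operatorname{cap}_\omega^{1+\tau}$ and that $\int|u-v|\,d\mu\le C\|u-v\|_{L^1(X)}^\gamma$ for all $\omega$-psh $u,v$ with values in $[-1,0]$, where $\tau,\gamma>0$. Then (1.1) has a Hölder continuous solution.*

This leaves three questions. Does the size of $\mu$ alone decide Hölder continuity? Can domination by capacity be replaced by the existence of a continuous subsolution? Is the solution unique?

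### 1.1. Hölder continuous potentials

A measure $\mu$ is *moderate* if for every open $U\subset X$, compact $K\subset U$ and compact family $\mathcal F\subset PSH(U)$ there is $\alpha>0$ with $\sup_{v\in\mathcal F}\int_Ke^{-\alpha v}d\mu<\infty$. Dinh, Nguyên and Sibony [DNS] proved that Monge–Ampère measures of Hölder continuous psh functions are moderate.

The converse is called the Dinh–Nguyên–Sibony conjecture in [KN21]. It is posed in [DDGHKZ], in [DGZ, Question 16], and in [DN], whose authors expected a negative answer. It was known for $n=1$ and for singularities with toric symmetry [DDGHKZ]. The general criteria of [DN], [KN21] and [DKN] assume that $\mu$ is Hölder continuous as a functional on a space of functions.

Let $B_R\subset\mathbb C^n$ be the ball of radius $R$ about $0$. For a polynomial $P\not\equiv0$ put
$$N_r(P)=\{z\in\mathbb C^n:\operatorname{dist}(z,\{P=0\})\le r\}.$$
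Fix finitely many charts of $X$, each identified with a neighbourhood of $\bar B_{10}$, whose unit balls cover $X$.

**Theorem A.** *The following are equivalent.*

- **(a)** *Equation (1.1) has a Hölder continuous solution.*
- **(b)** *$\mu$ is moderate.*
- **(c)** *There are $C,\alpha>0$ such that $\mu(E)\le C\exp\big(-\alpha\operatorname{cap}_\omega(E)^{-1/n}\big)$ for all Borel sets $E$.*
- **(d)** *There are $C,A,a>0$ such that, in each chart, $\mu(\bar B_1\cap N_r(P))\le C(\deg P)^Ar^a$ for all polynomials $P\not\equiv0$ and all $r>0$.*

*If $\omega$ is Kähler, they are also equivalent to:*

- **(e)** *There is $\alpha>0$ such that $e^{-\alpha v}\in L^1(\mu)$ for all $v\in PSH(X,\omega)$.*

Conditions (c) and (e) are the forms of the hypothesis used in [KN21] and [DGZ] respectively. The geometric criterion (d) is the key to the proof.

### 1.2. Subsolutions

On a strictly pseudoconvex domain, a bounded subsolution of the Dirichlet problem yields a bounded solution (Kołodziej [K95]), and a Hölder subsolution yields a Hölder solution (Nguyen [N]). Kołodziej asked whether a continuous subsolution yields a continuous solution [DGZ, Question 14]. This is true for $n=1$. It is also true when the modulus of continuity $\varpi$ of the subsolution satisfies
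$$\int_0^{1/2}\frac{\varpi(t)^{1/n}}{t|\log t|}\,dt<\infty$$
[KN20], for instance when $\varpi(t)=(\log\log\frac1t)^{-p}$ with $p>n$. The recent paper [HDLH] treats measures with approximate symmetries and leaves the general problem open. Kołodziej also asked whether, on a compact Kähler manifold, local bounded subsolutions yield a bounded solution [DGZ, Question 15].

**Theorem B.** *Let $n\ge2$.*

**(i)** *Let $\Omega\Subset\mathbb C^n$ be a smooth strictly pseudoconvex domain. There are $\varphi\in PSH(\Omega)\cap C(\bar\Omega)$, with $\varphi|_{\partial\Omega}=0$ and modulus of continuity $O(1/\log\log\frac1t)$, and a compactly supported positive measure $\mu\le(dd^c\varphi)^n$, such that the unique bounded psh solution of $(dd^cu)^n=\mu$, $u|_{\partial\Omega}=0$, is discontinuous.*

**(ii)** *There are a flat Kähler torus $(X,\omega)$ of dimension $n$, a continuous $\omega$-psh function $\varphi$, and a positive measure $\mu\le C\omega_\varphi^n$ with $\mu(X)=\int_X\omega^n$, such that $\omega_u^n=\mu$ has no bounded solution.*

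A positive answer to Question 15 was announced in the preprint [V]. Part (ii) contradicts that announcement. We have not analysed the argument of [V]. Our example is explicit, and its verification uses only facts (P1)–(P3) of Section 2.

### 1.3. Uniqueness

For Kähler $\omega$, bounded solutions of (1.1) are unique up to an additive constant [Bł]. For general Hermitian $\omega$ the constant $c$ is known to be unique. Uniqueness of $u$ was proved for smooth positive densities in [TW], and for densities bounded below by a positive constant in [KN19] and [KN21, Theorem 4.1]. We show that whether this positivity can be dropped depends on the dimension.

**Theorem C.**

**(i)** *Let $X=\mathbb P^3\times Y$, where $Y$ is any compact complex manifold, possibly a point. There are a Hermitian metric $\omega$ and smooth $\omega$-psh functions $u_\pm$ such that $u_+-u_-$ is not constant and $\omega_{u_+}^n=\omega_{u_-}^n=f\omega^n$. The smooth density $f$ is positive outside two real hypersurfaces.*

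**(ii)** *Let $(X,\omega)$ be any compact Hermitian surface and let $\mu\neq0$ be dominated by capacity. Then any two continuous $\omega$-psh solutions of $\omega_u^2=\mu$ differ by a constant.*

Part (ii) covers all nonnegative densities in $L^p$, $p>1$. The proofs of the three theorems are independent.

## 2. Standard facts

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, and $\operatorname{cap}(E,D)$ for the Bedford–Taylor relative capacity. We use the following facts about bounded psh functions; see [BT], [GZ17].

**(P1)** Let $D\Subset\mathbb C^n$ be open. If $\liminf_{z\to\partial D}(u-v)\ge0$ and $(dd^cu)^n\le(dd^cv)^n$, then $v\le u$. The same holds for $\omega$-psh functions with $\omega_u^n\le\omega_v^n$, where $\omega$ is Hermitian [KN15, Corollary 3.4].

**(P2)** $(dd^c(u+v))^n\ge(dd^cu)^n+(dd^cv)^n$. If $(dd^cu)^n\ge\nu$ and $(dd^cv)^n\ge\nu$, then $(dd^c\max(u,v))^n\ge\nu$.

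**(P3)** Let $f$ be the maximum of a constant and finitely many affine functions on $\mathbb R^n$ with nonnegative slopes. Then
$$\big(dd^cf(\log|z_1|,\dots,\log|z_n|)\big)^n=\sum_x n!\operatorname{vol}(\partial f(x))\,m_x .$$
Here $\partial f(x)$ is the subdifferential and $m_x$ is the Haar probability measure on the torus $\{\log|z_i|=x_i\ \forall i\}$. In particular, the closed polydisc with radii $r_i<1$ has capacity $\prod_i(\log\frac1{r_i})^{-1}$ in the unit polydisc.

## 3. Proof of Theorem A

Let $\mathcal L_0$ be the set of $v\in PSH(\mathbb C^n)$ with $v\le\log^+|z|+O(1)$ and $\sup_{B_{10}}v=0$. It is compact in $L^1_{loc}$.

**Theorem 3.1.** *Let $\mu$ be a finite positive measure supported in $\bar B_1$. The following conditions, each required for some positive constants, are equivalent.*

- **(L)** *$\mu\{v<-t\}\le Ce^{-\alpha t}$ for all $v\in\mathcal L_0$ and $t>0$.*
- **(C)** *$\mu(E)\le C\exp(-\alpha\operatorname{cap}(E,B_{10})^{-1/n})$ for all compact $E\subset\bar B_1$.*
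- **(T)** *$\mu(N_r(P))\le C(\deg P)^Ar^a$ for all polynomials $P\not\equiv0$ and all $r>0$.*
- **(H)** *$\int|u-v|\,d\mu\le C\|u-v\|^\gamma_{L^1(B_{10})}$ for all $u,v\in PSH(B_{10})$ with values in $[-1,0]$.*

Two implications are standard. By the Alexander–Taylor inequality [AT], for every $t<\operatorname{cap}(E,B_{10})^{-1/n}$ there is $v\in\mathcal L_0$ with $v<-t$ on $E$. So (L) implies (C).

Next, apply (H) to $\max(\frac v{2t},-1)$ and $\max(\frac v{2t},-\frac12)$, where $v\in\mathcal L_0$. This gives
$$\mu\{v<-2t\}\le C\operatorname{vol}(B_{10}\cap\{v<-t\})^\gamma.$$
The right side decays exponentially, uniformly in $v$, by the uniform Skoda integrability theorem. So (H) implies (L).

The new implications are (C)$\Rightarrow$(T)$\Rightarrow$(H).

### 3.1. (C) implies (T)

We cut a tube of thickness $r$ into pieces of size $r^{3\theta}$. There are $r^{-O(\theta)}$ pieces, and (C) bounds the measure of each by $r^{c\,\theta^{1-1/n}}$. For small $\theta$ the second exponent wins. The count is reminiscent of the Bombieri–Pila method [BP].

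Fix $\theta=\min\{\frac14,(\frac{\alpha}{12n})^n\}$. We prove the following by induction on $k=0,\dots,n$.

*If $P\not\equiv0$ has degree at most $d$, where $d\geq1$, and depends only on $z_1,\dots,z_k$ in some unitary coordinates, then*
$$\mu(N_r(P))\le C_k\,d^{2^k}r^{\theta^k}\qquad(r>0). \tag{3.1}$$

The case $k=n$ is (T). For $k=0$ the set $N_r(P)$ is empty.

Let $k\ge1$. Since $\mu$ is finite, we may assume that $r$ is smaller than a constant depending only on $n$ and $\alpha$. Put $\sigma=r^\theta$, so that $r\le\sigma^4$.

We may assume that $P$ is nonconstant and square-free. After a unitary change of $z_1,\dots,z_k$ and multiplication by a constant, $P$ is monic in $z_k$ with $\deg_{z_k}P=\deg P$. Its discriminant $\Delta(z_1,\dots,z_{k-1})$ is nonzero and has degree at most $d(d-1)$. Choose $b\in\mathbb C$ with $|b|\le1$ such that
$$R=\Delta\cdot P|_{z_k=b}\cdot P|_{z_k=b+1}\not\equiv0 .$$
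Then $\deg R\le2d^2$, so by induction
$$\mu(N_{3\sigma}(R))\le Cd^{2^k}r^{\theta^k}. \tag{3.2}$$

Write $z=(z',z_k)$, where $z'\in\mathbb C^{n-1}$ collects all the other coordinates. Tile $\mathbb C^{n-1}$ by cubes of diameter $\sigma^3$.

Let $x\in\bar B_1\cap N_r(P)\setminus N_{3\sigma}(R)$. Choose $y$ with $P(y)=0$ and $|x-y|\le r$, and let $\xi$ be the centre of a cube containing $y'$. Then $|x'-\xi|\le\sigma^3$, so $R$ has no zero on the ball $B(\xi,2\sigma)\subset\mathbb C^{n-1}$. On this ball the roots of $P(z',\cdot)$ are at most $d$ holomorphic functions, each omitting the values $b$ and $b+1$. One of them, $g$, satisfies $g(y')=y_k$, and $|y_k|\le2$.

Schottky's theorem, applied on complex lines through $y'$ in $B(y',3\sigma/2)$, gives $|g|\le M$ on $B(y',\sigma)$ with an absolute constant $M$. By the Schwarz lemma,
$$|g(z')-y_k|\le2M|z'-y'|/\sigma\quad\text{on }B(y',\sigma).$$
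In particular $|x_k-g(x')|\le r+2Mr/\sigma\le\sqrt r$. Hence, for small $r$, we have $x\in E\subset D\subset B_{10}$, where
$$E=\{\|z'-\xi\|\le\sigma^3,\ |z_k-g(z')|\le\sqrt r\},\qquad D=\{\|z'-\xi\|<\sigma^2,\ |z_k-g(z')|<1\}.$$

The map $z\mapsto(z'-\xi,\,z_k-g(z'))$ sends $E$ and $D$ biholomorphically to concentric polydiscs. By monotonicity of capacity and (P3),
$$\operatorname{cap}(E,B_{10})^{-1}\ge\operatorname{cap}(E,D)^{-1}=\Big(\log\frac1\sigma\Big)^{n-1}\cdot\frac12\log\frac1r=\frac1{2\theta}\Big(\log\frac1\sigma\Big)^n.$$
Thus (C), applied to $E\cap\bar B_1$, gives
$$\mu(E)\le C\sigma^{\alpha(2\theta)^{-1/n}}\le C\sigma^{6n}.$$

Each set $E$ is determined by a cube meeting $\{|z'|\le2\}$ and a root $g$. So at most $Cd\sigma^{-6(n-1)}$ such sets occur, and
$$\mu(N_r(P)\setminus N_{3\sigma}(R))\le Cd\sigma^6.$$
Together with (3.2) this proves (3.1). ∎

### 3.2. (T) implies (H)

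Put $M_ru(x)=\sup_{\bar B(x,r)}u$. The next lemma is a version, at a fixed scale, of Siu's theorem on the analyticity of Lelong level sets. Its proof adapts Demailly's approximation [De] to polynomials.

**Lemma 3.2.** *There are $C$ and $m_0$, depending only on $n$, with the following property. For every $u\in PSH(B_{10})$ with $-1\le u\le0$ and every integer $m\ge m_0$, there is a polynomial $P\not\equiv0$ of degree at most $(m+1)^{n+1}$ such that, for $0<r<1$,*
$$M_ru-M_{r/2}u\le\sqrt r+\frac{C\log(m/r)}m\qquad\text{on }\bar B_1\setminus N_{\sqrt r}(P).$$

*Proof.* Let $P_1,\dots,P_J$ be an orthonormal basis of the polynomials of degree at most $m$ in $L^2(B_3,e^{-2mu})$. Then $J\le(m+1)^n$. Put
$$P=P_1\cdots P_J,\qquad u_m=\frac1m\log\max_j|P_j|.$$
The mean value inequality for $|P_j|^2$ gives
$$u_m\le M_{r/2}u+\frac{C+n\log(1/r)}m\quad\text{on }\bar B_1. \tag{3.3}$$

Let $y\in B_3$. By the Ohsawa–Takegoshi theorem [OT] there is $f\in\mathcal O(B_{10})$ with $f(y)=e^{mu(y)}$ and $\int_{B_{10}}|f|^2e^{-2mu}\le C$. Since $u\le0$, we have $|f|\le C$ on $B_9$. So for $m\ge m_0$ the Taylor polynomial $Q$ of $f$ of degree $m$ at $0$ satisfies
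$$|f-Q|\le C3^{-m}\le\tfrac12e^{-m}\le\tfrac12e^{mu}\quad\text{on }B_3.$$
Thus $|Q(y)|\ge\frac12e^{mu(y)}$, and $Q$ has norm at most $C$ in $L^2(B_3,e^{-2mu})$. Expanding $Q$ in the basis gives $\sum_j|P_j(y)|^2\ge C^{-1}e^{2mu(y)}$. Hence
$$u\le u_m+\frac{C\log m}m\quad\text{on }B_3. \tag{3.4}$$

Finally let $x\in\bar B_1\setminus N_{\sqrt r}(P)$ and $|y-x|\le r$. On a complex line through $x$ and $y$, each $P_j$ has at most $m$ zeros, all at distance more than $\sqrt r$ from $x$. Factoring $P_j$ on this line gives $|P_j(y)|\le(1+\sqrt r)^m|P_j(x)|$. Therefore $u_m(y)\le u_m(x)+\sqrt r$. Combine this with (3.3) and (3.4). ∎

Assume (T). We may take $a\le1\le A$. Put $\beta=a/(4A(n+1))$ and, for small $r$, take $m=\lceil r^{-\beta}\rceil$. Use Lemma 3.2 outside $N_{\sqrt r}(P)$, and the bound $M_ru-M_{r/2}u\le1$ inside it. This gives
$$\int(M_ru-M_{r/2}u)\,d\mu\le C\Big(\sqrt r+r^\beta\log\frac1r+m^{A(n+1)}r^{a/2}\Big)\le Cr^{\beta/2}.$$
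By upper semicontinuity, $M_su\downarrow u$ at every point as $s\downarrow0$. Summing over the radii $2^{-j}r$ therefore gives
$$\int(M_ru-u)\,d\mu\le Cr^{\beta/2}, \tag{3.5}$$
with $C$ independent of $u$.

For $u,v$ as in (H), put $\Lambda=\|u-v\|_{L^1(B_{10})}$. The mean value inequality gives $u\le M_rv+Cr^{-2n}\Lambda$ on $\bar B_1$, and likewise with $u$ and $v$ exchanged. By (3.5),
$$\int|u-v|\,d\mu\le Cr^{\beta/2}+Cr^{-2n}\Lambda$$
for all small $r$. Optimizing in $r$ gives (H) with $\gamma=\beta/(\beta+4n)$. This proves Theorem 3.1. ∎

### 3.3. The global statement

Apply Theorem 3.1 to $\mu|_{\bar B_1}$ in each chart. On subsets of $\bar B_1$, the capacities $\operatorname{cap}_\omega$ and $\operatorname{cap}(\cdot,B_{10})$ are comparable [KN21, §2]. So each of (c) and (d) is equivalent to the validity of (L), (C), (T) and (H) in every chart.

If (a) holds, then locally $\mu\le C(dd^c(u+C|z|^2))^n$ with $u$ Hölder continuous, so (b) holds by [DNS]. Condition (b) gives (L) in each chart, hence (c) and (d).

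Assume (c). Then $\mu\le C\operatorname{cap}_\omega^2$, and (H) holds in each chart. After adding $C|z|^2$, subtracting a constant and rescaling, (H) applies to $\omega$-psh functions with values in $[-1,0]$. Summing over the charts verifies the hypotheses of Theorem 1.1(2), which gives (a).

Now let $\omega$ be Kähler. Then (b) implies (e), because the normalized $\omega$-psh functions form a compact family.

Assume (e). Suppose that for every $j\geq1$ there were an $\omega$-psh $v_j$ with $\sup v_j=0$ and $\int e^{-\alpha2^{-j}v_j}d\mu\ge j$. Then $\sum2^{-j}v_j$ would violate (e). Hence there are $C,\alpha'>0$ with $\int e^{-\alpha'v}d\mu\le C$ whenever $v$ is $\omega$-psh and $\sup v=0$. By [GZ05, Proposition 7.1], for compact $E$ the infimum of $\sup_Ev$ over these $v$ is at most $C-C^{-1}\operatorname{cap}_\omega(E)^{-1/n}$. Chebyshev's inequality gives (c). ∎

## 4. Proof of Theorem B

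We use a holomorphic disc defined by a lacunary series, in the spirit of Jones's complete bounded curves [J]. Along each of $N$ disjoint annuli in this disc, we trade some convexity of a fixed quadratic function for Monge–Ampère mass. Each trade changes the function by $O(\delta)$. The changes have disjoint supports, so the subsolution moves by only $O(\delta)$ in total. In the solution, the $N$ contributions add up to a depth of order $N\delta$.

### 4.1. The building block

Write $z=(z',z_n)\in\mathbb C^{n-1}\times\mathbb C$. Put $S(z)=150|z'|^2$ and $q=100$. A *block* depends on an integer $N\ge1$ and numbers $0<\delta,c\le\frac18$ and $0<\varepsilon\le1$. Put
$$F(\zeta)=\sqrt\delta\sum_{j=1}^N\zeta^{q^j},\qquad\eta=\frac\delta{1500\,nN}.$$
Define global holomorphic coordinates $(\zeta,w)\in\mathbb C\times\mathbb C^{n-1}$ by
$$z'=F(\zeta)e_1+\eta w,\qquad z_n=c+\tfrac c4\zeta,$$
where $e_1=(1,0,\dots,0)$. Let $D=\{|\zeta|<1,\ \|w\|<1\}$. Its centre is the point $p$ with $z'=0$ and $z_n=c$. Since $|F|\le N$ on $\bar D$,
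$$\big|S-150|F|^2\big|\le150(2\eta N+n\eta^2)<\delta/2\quad\text{on }\bar D. \tag{4.1}$$
Let $\langle\cdot\rangle$ denote the mean over $|\zeta|=1$. The sum $q^i+q^j$ determines $\{i,j\}$, so
$$\langle|F|^2\rangle=N\delta,\qquad\langle|F|^4\rangle\le2(N\delta)^2. \tag{4.2}$$

For $1\le j\le N$ put $a_j=\exp(-q^{-j})$ and $b_j=a_j^{1/\varepsilon}$. Let $m_j$ be the Haar probability measure on the torus
$$T_j=\{|\zeta|=a_j,\ |w_1|=\dots=|w_{n-1}|=b_j\}\subset D.$$
Define
$$g=\max(\log|\zeta|,\ \varepsilon\log\|w\|),\qquad G_j=\max(q^jg,-1),\qquad\nu=\varepsilon^{n-1}\sum_{j=1}^N(\delta q^j)^nm_j.$$
By (P3), $(dd^c(\delta G_j))^n$ is the $j$-th term of $\nu$.

**Lemma 4.1.** *Let $v$ be bounded and psh on $D$, with $(dd^cv)^n\ge A^n\nu$ for some $A>0$. Suppose $v\le f(\zeta)$, where $f$ is continuous and subharmonic on $\mathbb C$. Then*
$$v(p)\le\langle f\rangle-AN\delta/2.$$

*Proof.* Put $W=\frac\delta2\sum_jG_j$. Then $W=0$ on $\partial D$ and $W(p)=-N\delta/2$. Also $W=\chi(g)$, where $\chi$ is convex and piecewise linear, with breaks at the points $-q^{-j}$. Its slope just to the right of $-q^{-j}$ is $s_j=\frac\delta2\sum_{i\le j}q^i\le\delta q^j$. With $s_0=0$, (P3) gives
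$$(dd^cW)^n=\varepsilon^{n-1}\sum_j(s_j^n-s_{j-1}^n)m_j\le\nu.$$
Let $H(\zeta)$ be the Poisson integral of $f$ on the unit disc. Then $v-H\le0$ and $(dd^c(v-H))^n\ge(dd^c(AW))^n$. By (P1), $v-H\le AW$. Evaluate at $p$. ∎

**Lemma 4.2.** *Let $h$ be continuous on $\bar D$, with $h+\tau|z|^2$ psh on $D$ for some $\tau\ge0$. Assume*
$$h\ge-1\text{ on }\bar D,\qquad h\ge\tfrac32\text{ on }\bar D\cap\{\|w\|=1\},\qquad h=-1\text{ on every }T_j. \tag{4.3}$$
*Then there is a continuous $\psi$ with compact support in $D$ and $0\le\psi\le3\delta$ such that*
$$\Psi=S+\delta(h+\tau|z|^2)+\psi$$
*is psh on $D$ and $(dd^c\Psi)^n\ge\nu$.*

*Proof.* Put $t_j=1+q^j\log|\zeta|$. The annuli $\{|t_j|\le\frac12\}$ are disjoint and lie in the unit disc. On the $j$-th annulus, $e^{-3/2}\le|\zeta|^{q^j}\le e^{-1/2}$, so
$$|\zeta F'(\zeta)|\ge\sqrt\delta\,q^j\Big(e^{-3/2}-\sum_{i\ge1}q^{-i}-\sum_{i\ge1}q^ie^{-q^i/2}\Big)\ge\frac{\sqrt\delta\,q^j}5.$$
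Since $\partial_\zeta\partial_{\bar\zeta}(t_j^2)=q^{2j}/(2|\zeta|^2)$, the function $150|F|^2-12\delta t_j^2$ is subharmonic there. Hence
$$\Phi_j=150|F|^2-12\delta t_j^2+\delta(1+G_j)$$
is psh on $U_j=\{|t_j|<\frac12,\ \|w\|<1\}$, and $(dd^c\Phi_j)^n\ge(dd^c(\delta G_j))^n$.

Put $\psi_j=\Phi_j-S-\delta h$. From (4.1), (4.3) and $0\le1+G_j\le1$ we get the following bounds on $\bar U_j$.

- Where $\|w\|=1$: $\ \psi_j<\delta(\frac12+1-\frac32)=0$.
- Where $|t_j|=\frac12$: $\ \psi_j<\delta(\frac12-3+1+1)<0$.
- On $T_j$, where $t_j=0$ and $G_j=h=-1$: $\ \psi_j>\delta(-\frac12+1)>0$.
- Everywhere: $\ \psi_j\le3\delta$.

Let $\psi=\max(\psi_j,0)$ on each $U_j$, and $\psi=0$ elsewhere. By the first two bounds, $\psi$ is continuous with compact support in $\bigcup U_j$. On $U_j$,
$$\Psi=\max\big(\Phi_j+\delta\tau|z|^2,\ S+\delta(h+\tau|z|^2)\big),$$
so $\Psi$ is psh on $D$. By the third bound, $\Psi=\Phi_j+\delta\tau|z|^2$ near $T_j$. Hence $(dd^c\Psi)^n\ge\nu$. ∎

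In both examples we use a sequence of blocks with $c_k=\delta_k=2^{-k}$, $k\ge3$. From now on a subscript $k$ refers to the $k$-th block. The sets $D_k$ lie in the pairwise disjoint slabs $\{|z_n-c_k|<c_k/4\}$.

### 4.2. Proof of (i)

After a translation and a dilation, $\Omega$ contains the closure of $Q=\{|z'|<25,\ |z_n|<1\}$. Fix a ball $B\supset\bar\Omega$. For the $k$-th block take
$$N=N_k=2^k=1/\delta_k,\qquad\varepsilon=q^{-10N},\qquad h_k=\max(2+3q^N\varepsilon\log\|w\|,\,-1).$$
The function $h_k$ is psh on $\mathbb C^n$ and satisfies (4.3). Let $\psi_k$ be the function $\psi$ constructed in Lemma 4.2 with $\tau=0$, and put $f_k=\delta_kh_k+\psi_k$. Then $S+f_k$ is psh on $\mathbb C^n$.

On $B$ we have $|\zeta|\le CN$. So for $k\ge k_0$, with $k_0$ large, the coordinates $\zeta,w$ and their first derivatives in $z$ are bounded on $B$ by $\exp(q^{2N})$. In particular $|f_k|\le6/N_k$ on $B$. We use only the blocks with $k\ge k_0$.

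**The subsolution.** The series $\Phi=S+\sum_kf_k$ converges uniformly on $B$. Its partial sums are psh, because the $h_k$ are psh and the $\psi_k$ have disjoint supports. On $D_k\cap B$, the function $\Phi$ equals $S+f_k$ plus a psh function. Hence $(dd^c\Phi)^n\ge\sum_k\nu_k$ on $B$.

In the maxima defining $h_k$ and the $G_j$, the term containing $\log\|w\|$ is active only where $\|w\|\ge e^{-1/\varepsilon}$. On the sets $U_j$ we have $|\zeta|\ge e^{-1}$. It follows that, for large $k_0$, $f_k$ has Lipschitz constant at most $\exp(q^{11N_k})$ on $B$.

For small $t$, define $N_*$ by $q^{11N_*}=\frac12\log\frac1t$. If $x,y\in B$ and $|x-y|\le t$, then
$$|\Phi(x)-\Phi(y)|\le Ct+\sum_{N_k\le N_*}\sqrt t+\sum_{N_k>N_*}\frac{12}{N_k}\le Ct+N_*\sqrt t+\frac{24}{N_*}\le\frac C{\log\log\frac1t}.$$

Let $\varrho$ be a smooth psh defining function of $\Omega$. Put $\varphi=\max(\Phi-C_1,\,C_2\varrho)$, where $C_1>\max_{\bar\Omega}\Phi$ and $C_2$ is so large that $\varphi=\Phi-C_1$ near $\bar Q$. Then $\varphi$ vanishes on $\partial\Omega$, has the stated modulus of continuity, and
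$$\mu:=\mathbf 1_Q\sum_k\nu_k\le(dd^c\varphi)^n.$$
By Kołodziej's subsolution theorem [K95] and (P1), there is a unique bounded psh $u$ with $(dd^cu)^n=\mu$ and zero boundary values. It satisfies $u\leq 0$.

**Claim 1: $u(p_k)\le-\frac38$ for all $k$.** On $D_k$ we have $|f_k|\le5\delta_k\le1$. So the function
$$V=S+f_k-150\cdot25^2+2$$
is positive near $D_k\cap\{|z'|=25\}$. Define $v=\max(u,V)$ on $D_k\cap Q$, and $v=V$ on $D_k\setminus Q$. Then $v$ is bounded and psh on $D_k$, and $(dd^cv)^n\ge\nu_k$ by (P2). By (4.1) and the inequality $(x-y)^+\le x^2/(4y)$ for $y>0$,
$$v\le V^+\le150(|F|^2-600)^+\le|F|^4/16.$$
Since $N\delta=1$, Lemma 4.1 and (4.2) give $u(p_k)\le v(p_k)\le\frac18-\frac12$.

**Claim 2: $u(0)\ge-\frac18$.** In the coordinates of the $k$-th block put
$$v_k=q^{-4N}\sum_{j=1}^N\Big(\log\max\big(b_j|\zeta|/a_j,\ \|w\|,\ b_j\big)-q^{2N}\Big).$$
This function is continuous, psh and nonpositive on $B$. Since $n\ge2$, we have $\varepsilon^{n-1}q^{Nn}\le q^{-4Nn}$. So (P2) and (P3) give
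$$(dd^cv_k)^n\ge q^{-4Nn}\sum_jm_j\ge\nu_k.$$
At $z=0$ we have $\zeta=-4$ and $\|w\|=F(-4)/\eta\ge1$, because $q$ is even. Hence $v_k(0)\ge-N_kq^{-2N_k}$.

Let $u_l$ be the bounded solution with zero boundary values for the measure $\mathbf 1_Q\sum_{k\le l}\nu_k$. By (P1), the sequence $u_l$ decreases, $u_l\ge\varphi$, and $u_l\ge\sum_{k\le l}v_k$. By the Bedford–Taylor convergence theorem and uniqueness, its limit is $u$. Therefore
$$u(0)\ge-\sum_kN_kq^{-2N_k}\ge-\tfrac18.$$

Since $p_k\to0$, the two claims show that $u$ is discontinuous at $0$. ∎

### 4.3. Proof of (ii)

Let $X=\mathbb C^n/(10\mathbb Z[i])^n$ and $\omega=dd^c|z|^2$. Take $N_k=4^k$, so that $N_k\delta_k=2^k$.

Each $\bar D_k$ injects into $X$. Indeed, two congruent points of $\bar D_k$ have the same $\zeta$, and then their values of $\eta w$ are small and congruent, hence equal. The images of the $D_k$ in $X$ are disjoint.

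Fix two auxiliary functions:

- a lattice-periodic function $\Gamma\le0$ on $\mathbb C^{n-1}$, smooth off the lattice and equal to $\log|z'|$ near $0$;
- a smooth $\beta:\mathbb C\to[-1,2]$, equal to $-1$ for $|z_n|\le1$ and to $2$ for $|z_n|\ge2$.

Note that $dd^c\Gamma\ge-C\,dd^c|z'|^2$. Choose $\tau>0$ with $dd^c\beta\ge-\tau\omega$. On $\{|z_n|<3\}$ put
$$h_k=\max\big(2+\varepsilon_k'\,\Gamma(z'-F(\zeta)e_1),\ \beta(z_n)\big).$$
This function is periodic in $z'$ and equals $2$ for $|z_n|\ge2$. Extended by $2$, it defines a continuous function $X\to[-1,2]$.

Choose $\varepsilon'_k>0$ so small that $dd^ch_k\ge-\tau\omega$ on $X$ and $h_k\ge\frac32$ on $\bar D_k\cap\{\|w\|=1\}$. Then choose the block parameter $\varepsilon_k$ so small that $h_k=-1$ on all the tori $T_j$ and $4^n\nu_k(X)\le2^{-k}\int_X\omega^n$. Lemma 4.2 gives $\psi_k$, which we regard as a function on $X$.

The series $\phi=\sum_k(\delta_kh_k+\psi_k)$ converges uniformly. Put $L=150+\tau$. We have $dd^cS\le150\,\omega$ and $\sum\delta_k\le1$, and the $\psi_k$ have disjoint supports. So Lemma 4.2 gives
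$$L\omega+dd^c\phi\ge0,\qquad(L\omega+dd^c\phi)^n\ge\sum_k\nu_k.$$
Put $\varphi=\phi/(2L)$ and $\mu=4^n\sum_k\nu_k+b\,\omega^n$, where $b\in(0,1)$ is chosen so that $\mu(X)=\int_X\omega^n$. Since $\omega_\varphi=\frac12\omega+\frac1{2L}(L\omega+dd^c\phi)$, we have $\mu\le(8L)^n\omega_\varphi^n$.

Suppose that $u$ is a bounded $\omega$-psh function with $\omega_u^n=\mu$, normalized by $u\le0$. On $D_k\subset\mathbb C^n$, the psh function $v=u+|z|^2$ satisfies $(dd^cv)^n\ge4^n\nu_k$ and $v\le|F|^2+2$. Lemma 4.1 with $A=4$, together with (4.2), gives
$$u(p_k)\le v(p_k)\le N_k\delta_k+2-2N_k\delta_k=2-2^k.$$
This holds for all $k$, contradicting the boundedness of $u$. ∎

## 5. Proof of Theorem C

### 5.1. Non-uniqueness for $n\ge3$

It suffices to treat $\mathbb P^3$. On $\mathbb P^3\times Y$ one then takes a product metric and pulls back $u_\pm$.

Outside the two lines $\{Z_0=Z_1=0\}$ and $\{Z_2=Z_3=0\}$, put
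$$t=\log\frac{|Z_0|^2+|Z_1|^2}{|Z_2|^2+|Z_3|^2},$$
$$\alpha_1=dd^c\log(|Z_0|^2+|Z_1|^2),\qquad\alpha_2=dd^c\log(|Z_2|^2+|Z_3|^2),\qquad\alpha_3=dt\wedge d^ct.$$
This open set is a $\mathbb C^*$-bundle over $\mathbb P^1\times\mathbb P^1$. The forms $\alpha_1,\alpha_2$ are pulled back from the two factors, and $\partial t$ does not vanish along the fibres. So the $\alpha_i$ are semipositive of rank one, and $\alpha_1\wedge\alpha_2\wedge\alpha_3>0$. For any smooth function $\Phi$ on $\mathbb R$,
$$dd^c\Phi(t)=\Phi'(t)(\alpha_1-\alpha_2)+\Phi''(t)\alpha_3.$$

Let $p(t)=\varepsilon e^{-1/(1-t^2)}$ for $|t|<1$, and $p(t)=0$ otherwise. Put
$$a=(1-t)^2,\qquad b=(1+t)^2,\qquad s=\frac12\Big(1-\frac{p^2}{ab}\Big).$$
The function $s$ extends smoothly across $t=\pm1$. For small $\varepsilon>0$ we have $p\le\frac12\min(a,b)$, $s\ge\frac38$ and $|p'|\le\frac14$. Since $ab\,p'=-2tp$ and $b-a=4t$,
$$(ab-p^2)p'+(b-a)ps=0. \tag{5.1}$$

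Let $\chi:\mathbb R\to[0,1]$ be smooth and compactly supported, with $\chi=1$ on $[-2,2]$. Define
$$\theta=\chi(t)(a\alpha_1+b\alpha_2+s\alpha_3)+(1-\chi(t))\,\omega_{FS},\qquad\phi=\int_{-\infty}^tp,\qquad\psi=\chi(t)t^2.$$
All three extend smoothly to $\mathbb P^3$. On $\{|t|>1\}$, including the two lines, $\theta\pm dd^c\phi=\theta>0$. On $\{|t|\le2\}$,
$$\theta\pm dd^c\phi=(a\pm p)\alpha_1+(b\mp p)\alpha_2+(s\pm p')\alpha_3.$$
These forms are semipositive, and they are positive where $|t|\ne1$. By (5.1), the product
$$(a\pm p)(b\mp p)(s\pm p')=\big(ab-p^2\pm(b-a)p\big)(s\pm p')$$
does not depend on the sign. Hence $(\theta+dd^c\phi)^3=(\theta-dd^c\phi)^3$ on $\mathbb P^3$.

Finally, $\omega=\theta+\kappa\,dd^c\psi$ is a Hermitian metric for small $\kappa>0$. On $\{|t|\le2\}$ its coefficients are
$$(1-t)^2+2\kappa t,\qquad(1+t)^2-2\kappa t,\qquad s+2\kappa,$$
which are positive for $0<\kappa<1$. On the compact set $\{|t|\ge2\}$, the form $\theta$ is already positive.

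The functions $u_\pm=\pm\phi-\kappa\psi$ satisfy $\omega_{u_\pm}=\theta\pm dd^c\phi$, and $u_+-u_-=2\phi$ is not constant. Their common density vanishes only on the hypersurfaces $t=\pm1$. ∎

### 5.2. Uniqueness on surfaces

Let $u,v$ be continuous $\omega$-psh functions with $\omega_u^2=\omega_v^2=\mu$.

**Lemma 5.1.** *Let $U$ be an open neighbourhood of the set where $u-v$ attains its maximum. There is no $w\in PSH(U,\omega)\cap L^1_{loc}(U)$ satisfying either of the following:*

1. *$w$ is continuous and $\omega_w^2\ge4\mu$ on $U$;*
2. *$dd^cw\ge\omega$ on $U$.*

*Proof.* In case 1 we have $\omega_u\wedge\omega_w\ge2\mu$. For closed $\omega$ this is Dinew's mixed Monge–Ampère inequality [Di], which applies because $\mu$ does not charge pluripolar sets. In general, apply it on small balls to a form with constant coefficients lying between $\omega$ and $(1+\epsilon)\omega$. This gives $(\omega_u+\epsilon\omega)\wedge(\omega_w+\epsilon\omega)\ge2\mu$ on $U$, and we let $\epsilon\to0$.

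For small $s>0$, put $\tilde u=(1-2s)u+sw$ in case 1. Then $\omega_{\tilde u}=\Theta+s\omega$, where $\Theta=(1-2s)\omega_u+s\omega_w$ satisfies
$$\Theta^2\ge\big((1-2s)+2s\big)^2\mu=\mu.$$
In case 2 put $\tilde u=u+sw$, so that $\omega_{\tilde u}\ge\omega_u+s\omega$.

Take a neighbourhood $U'\Subset U$ of the maximum set. The function $w$ is bounded above on $\bar U'$ and finite on a dense set. So for small $s$, the upper semicontinuous function $\tilde u-v$ attains its maximum over $\bar U'$ at some $x_0\in U'$.

Work in a small coordinate ball centred at $x_0$. In case 2, replace $w$ there by $\max(w,C|z|^2-L)$, with $C$ and then $L$ large. This makes $w$ bounded, and preserves both $dd^cw\ge\omega$ and the maximum at $x_0$.

In both cases, for small $\epsilon>0$, the function $\hat u=\tilde u-\epsilon|z|^2$ is $\omega$-psh and satisfies $\omega_{\hat u}^2\ge\omega_v^2$. But $\hat u-v$ is larger at $x_0$ than its supremum on the boundary of the ball. This contradicts (P1). ∎

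We now show that if $u-v$ is not constant, such a $w$ exists near its maximum set or near its minimum set. The argument adapts the construction of Kähler currents by Buchdahl and Lamari.

Write $\alpha\cdot\beta=\int_X\alpha\wedge\beta$. A *Gauduchon metric* on a surface is a Hermitian metric $G$ with $dd^cG=0$. We use three known results.

- Every Hermitian metric is conformal to a Gauduchon metric [Ga].
- If $G$ is Gauduchon and $\alpha$ is a smooth real $dd^c$-closed $(1,1)$-form with $\alpha\cdot G=0$, then $\alpha\cdot\alpha\le0$ [Bu].
- If a smooth real $(1,1)$-form $\alpha$ satisfies $\alpha\cdot G\ge0$ for all Gauduchon $G$, then $\alpha+dd^cw\ge0$ for some distribution $w$ [La, Lemme 3.3].

The second result implies that, for Gauduchon metrics $G,G',G''$ with $G\cdot G=1$,
$$G'\cdot G''\le2\,(G\cdot G')(G\cdot G''). \tag{5.2}$$
Indeed, write $G'=a'G+\alpha'$ and $G''=a''G+\alpha''$, with $\alpha',\alpha''$ orthogonal to $G$. Since $G'\cdot G'>0$, we have $0\le-\alpha'\cdot\alpha'\le a'^2$, and likewise for $\alpha''$. The Cauchy–Schwarz inequality gives $|\alpha'\cdot\alpha''|\le a'a''$, which proves (5.2).

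Suppose that $u-v$ is not constant. Choose a smooth $\chi\ge0$ that vanishes near the maximum set of $u-v$ and is positive on its minimum set. For $M>0$ put
$$\gamma_M=(1+M\chi)\omega,\qquad\lambda_M=\inf\{G\cdot\gamma_M:\ G\text{ Gauduchon},\ G\cdot G=1\}.$$
The numbers $\lambda_M$ are nondecreasing in $M$.

**Case 1: $\lambda_M\to\infty$.** Let $w$ be smooth with $\gamma:=\gamma_M+dd^cw>0$. Let $G=g\gamma$ be the Gauduchon metric conformal to $\gamma$ with $G\cdot G=1$. By Stokes' theorem and Cauchy–Schwarz,
$$\lambda_M\le G\cdot\gamma_M=\int_Xg\,\gamma^2\le\Big(\int_X\gamma^2\Big)^{1/2}.$$
By Richberg approximation, $\int_X(\gamma_M+dd^cw)^2\ge\lambda_M^2$ for every continuous $\gamma_M$-psh $w$.

Since $\operatorname{cap}_\omega\le\operatorname{cap}_{\gamma_M}$, Theorem 1.1(1) gives a continuous $\gamma_M$-psh $w$ with $(\gamma_M+dd^cw)^2=c\mu$. Then $c\ge\lambda_M^2/\mu(X)\ge4$ for large $M$. Near the maximum set we have $\gamma_M=\omega$. This contradicts Lemma 5.1.

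**Case 2: $\lambda_M$ is bounded.** Choose Gauduchon metrics $G_M$ with $G_M\cdot G_M=1$ and $G_M\cdot\gamma_M\le C$. Then the $G_M$ have bounded mass, and $G_M\to0$ weakly on $\{\chi>0\}$ as $M\to\infty$.

Fix a Gauduchon metric $G_*\ge\omega$ and a constant $C'$ with $G_M\cdot G_*\le C'$ for all $M$. By (5.2), $(2C'G_M-G_*)\cdot G\ge0$ for every Gauduchon $G$. Lamari's lemma gives distributions $w_M$, normalized to have mean zero, with
$$R_M:=2C'G_M-G_*+dd^cw_M\ge0.$$
Since $R_M\cdot G_*\le2C'^2$, the currents $R_M$, and hence the currents $dd^cw_M$, have bounded mass. The operator $w\mapsto dd^cw\wedge\omega$ is elliptic, and its kernel consists of the constants. So a subsequence of $w_M$ converges to a distribution $w$.

In the limit, $dd^cw\ge G_*\ge\omega$ on $\{\chi>0\}$. In particular $w$ is represented there by a psh function. This set is a neighbourhood of the maximum set of $v-u$, which contradicts Lemma 5.1 with $u$ and $v$ exchanged.

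Both cases are impossible, so $u-v$ is constant. ∎
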